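# Equivalence of Real-Time Deterministic Pushdown Automata Is Elementary

Claude

*Autonomous unpublished manuscript*

**Abstract.** A deterministic pushdown automaton (DPDA) is real-time if each of its moves reads a letter. Equivalence of such automata has been known to be decidable since the 1980s, but the best upper bound has been the non-elementary one for arbitrary DPDAs. We show that two inequivalent real-time DPDAs differ on a word of at most fourfold exponential length. Hence, their equivalence problem is elementary. No synchronization of the two stacks is assumed. We then extend the complexity bound to the case where only one of the two automata is real-time.

## 1 Introduction

Deterministic pushdown automata (DPDAs) model deterministic recursive programs over finite data. Their equivalence problem is decidable [16], but its complexity is poorly understood. The best known upper bound is a tower of exponentials whose height grows with the input [18, 10], whereas the best known lower bound is P-hardness (cf. [11]).

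One way to make such problems easier is to reveal a part of each run. Visibly pushdown automata reveal the type of every stack operation [1]. Bollig's one-counter automata with counter observability reveal the counter value at every letter [4]. In both models, two automata reading the same word can be made to move their storage in lockstep. The decision procedures, which even allow nondeterminism, rest on this fact.

In this paper, we ask how little a deterministic automaton has to reveal. We study *real-time* DPDAs, in which every move reads a letter. An observer thus learns that a move takes place, but nothing about its effect on the stack. Two equivalent automata may work at different speeds, and one may push while the other pops. We show that equivalence is elementary nevertheless:

- Two inequivalent real-time DPDAs differ on a word of at most fourfold exponential length (Theorem 11).
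- Equivalence of a real-time DPDA and an *arbitrary* DPDA is in co-4NEXPTIME (Theorem 14).

We do not settle the case of two arbitrary DPDAs.

**Related Work.** Equivalence was shown decidable for real-time DPDAs accepting by empty stack by Oyamaguchi, Honda, and Inagaki [14], building on Valiant's techniques [19]. Romanovskii [15] and Oyamaguchi [13] proved it decidable for all real-time DPDAs, and [13] also covers the case where only one automaton is real-time. We know of no earlier elementary bound for these two problems.

Elementary bounds are known for other subclasses, including simple grammars [7], automata with a fixed number of turns [17], and deterministic one-counter automata [3]. Determinism is essential for our result, as bisimilarity of nondeterministic real-time pushdown automata is non-elementary [2].

Our view of configurations as terms follows Jančar [9, 10]. The elimination of variables in Section 3.2 is a standard ingredient of the proofs of Sénizergues, Stirling, and Jančar. They apply it to ever larger terms, whereas we apply it to one fixed finite family. This is made possible by Lemma 5, which is in the spirit of the comparisons of stack heights and the stack replacements in [19, 14, 13]. Section 4 uses the division-ring argument of Harju and Karhumäki [6].

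**Outline.** Section 2 introduces the automata, terms, and equivalence levels. Section 3 bounds the length of shortest distinguishing words. Section 4 compares a real-time DPDA with an arbitrary one, and Section 5 concludes. Two routine proofs are given in the appendix.

## 2 Real-Time Deterministic Pushdown Automata

The empty word is $\varepsilon$, and $\Gamma^{\le h}$ is the set of words over $\Gamma$ of length at most $h$. We let $\min\emptyset=\infty$.

### 2.1 Pushdown Automata and Their Semantics

**Definition 1 (DPDA).** A *DPDA* is a tuple $\mathcal A=(Q,\Sigma,\Gamma,\iota,\bot,F,\delta)$. Here, $Q$, $\Sigma$, and $\Gamma$ are finite sets of states, letters, and stack symbols, $\iota\in Q$ is the initial state, $\bot\in\Gamma$ is the bottom symbol, and $F\subseteq Q$ is the set of final states. The partial function
$$\delta:Q\times\Gamma\times(\Sigma\cup\{\varepsilon\})\to Q\times\Gamma^{\le 2}$$
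satisfies two conditions:

- If $\delta(p,X,\varepsilon)$ is defined, then $\delta(p,X,a)$ is undefined for all $a\in\Sigma$.
- The symbol $\bot$ is always replaced by a word ending in $\bot$.

We call $\mathcal A$ *real-time* if the domain of $\delta$ is $Q\times\Gamma\times\Sigma$.

If $\delta(p,X,a)=(q,\gamma)$, there is a move $pX\beta\xrightarrow{a}q\gamma\beta$ for every $\beta\in\Gamma^*$. A *configuration* is a word $p\alpha\in Q\Gamma^*\bot$, and its *height* is $|\alpha|$. Its language consists of the words that lead from it to a configuration with a final state. We write $c\equiv c'$ if $c$ and $c'$ have the same language, and $L(\mathcal A)$ for the language of $\iota\bot$.

The usual variants of real-time automata allow missing transitions, longer right-hand sides, or acceptance by empty stack. They can be brought into the above form in polynomial time. Moreover, any DPDA becomes real-time if its $\varepsilon$-moves are made observable by a fresh letter.

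**Example 2.** Suppose that, on the letter $a$, state $p$ pops $X$ and state $q$ pushes $X$, neither changing the state. Suppose also that $p\bot\xrightarrow{a}p\bot$ and that both states are final. Over $\Sigma=\{a\}$, we have $pX^m\bot\equiv q\bot$, although the two stacks move in opposite directions for $m$ steps. The common behavior, however, is that of a short loop. The proof of Lemma 5 shows that this is a general phenomenon.

Until the end of Section 3, we fix a real-time DPDA $\mathcal A$ and let $n=|Q|$.

**Terms.** A *term* is a finite or infinite tree with finitely many distinct subtrees. Its leaves are variables. Every other node is labeled by a pair $pX\in Q\times\Gamma$ and has one child for each state. For a tuple $\tau=(\tau_q)_{q\in Q}$ of terms, a state $p$, and $\gamma\in\Gamma^*$, we define the term $p\gamma\tau$ as follows:

- $p\varepsilon\tau=\tau_p$;
- $pX\gamma\tau$ has the root label $pX$ and the children $(q\gamma\tau)_{q\in Q}$.

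Thus, $p\gamma\tau$ runs on the stack $\gamma$ and continues as $\tau_q$ if it empties that stack in state $q$.

Letters act on terms. If $\delta(p,X,a)=(q,\gamma)$, then $(pX\tau)\cdot a=q\gamma\tau$. For a variable $x$, we let $x\cdot a=x$. The action extends to words. The *output* $\mathrm{out}(pX\tau)$ is $1$ if $p\in F$ and $0$ otherwise, and $\mathrm{out}(x)=x$.

**Definition 3 (level).** A *witness* for terms $s,t$ is a word $u$ with $\mathrm{out}(s\cdot u)\ne\mathrm{out}(t\cdot u)$. The *level* $\mathrm{lev}(s,t)\in\mathbb N\cup\{\infty\}$ is the minimal length of a witness.

We identify a configuration $p\alpha$ with the term $p\alpha\xi$, where $\xi$ is a fixed tuple of variables. These variables are never reached. The level of two configurations is therefore the length of a shortest word in the symmetric difference of their languages.

Substitutions are written on the right, so $t\theta\sigma$ is obtained by applying first $\theta$ and then $\sigma$.

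### 2.2 Standard Results for Terms and Levels

Let $\mathrm{Pop}(p,\gamma)$ be the set of states $q$ such that some word leads from $p\gamma$ to $q$ with empty stack. If $p'\gamma'$ is reachable from $p\gamma$, then $\mathrm{Pop}(p',\gamma')\subseteq\mathrm{Pop}(p,\gamma)$. We set
$$M=2^{n^2|\Gamma|}.$$
The following facts are proved in Appendix A.

**Lemma 4.**

1. $\mathrm{lev}(s',t)\ge\min\{\mathrm{lev}(s',s),\mathrm{lev}(s,t)\}$. Hence, $\mathrm{lev}(s',s)>\mathrm{lev}(s,t)$ implies $\mathrm{lev}(s',t)=\mathrm{lev}(s,t)$.
2. $\mathrm{lev}(s\cdot u,t\cdot u)\ge\mathrm{lev}(s,t)-|u|$. If $0<\mathrm{lev}(s,t)<\infty$, then some letter decreases the level by exactly one.
3. $\mathrm{lev}(p\gamma\tau,p\gamma\tau')\ge|\gamma|+\min_{q\in\mathrm{Pop}(p,\gamma)}\mathrm{lev}(\tau_q,\tau'_q)$.
4. Let $\mu=\min_x\mathrm{lev}(x\sigma,x\sigma')$. Then $\mathrm{lev}(t\sigma,t\sigma')\ge\mu$. If $t$ is not a variable, then $\mathrm{lev}(t\sigma,t\sigma')\ge\mu+1$.
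5. $\mathrm{lev}(s\sigma,t\sigma)\ge\mathrm{lev}(s,t)$. If $u$ is a shortest witness for $s,t$, then $(s\sigma)\cdot u=(s\cdot u)\sigma$ and $(t\sigma)\cdot u=(t\cdot u)\sigma$.
6. If $q\in\mathrm{Pop}(p,\gamma)$, then some word of length at most $M|\gamma|$ leads from $p\gamma$ to $q$.

A set of terms is *closed* if it contains all subterms of its elements. For a set $G$ of terms, let
$$\mathsf{Stk}_h(G)=\{p\gamma\tau\mid p\in Q,\ \gamma\in\Gamma^{\le h},\ \tau\in G^Q\}.$$
This set contains $G$, and it is closed if $G$ is. We write $\mathsf{Stk}^d_h$ for the $d$-fold iterate of $\mathsf{Stk}_h$.

Let $G$ be closed. A *presentation* over $G$ is an expression $p\gamma\tau$ with $\tau\in G^Q$ such that $\gamma\neq\varepsilon$ or $\tau_p$ is a variable. Its *height* is $|\gamma|$. Every element of $G$ has a presentation of height at most one.

A presentation reads a letter by applying $\delta$ to its stack. If this empties the stack, the resulting element of $G$ is presented anew with height at most one. Each letter changes the height by at most one. In particular, for $h\ge1$,
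$$t\in\mathsf{Stk}_h(G)\quad\text{implies}\quad t\cdot u\in\mathsf{Stk}_{h+|u|}(G).\tag{1}$$

## 3 Bounding the Length of Shortest Witnesses

We first describe the proof informally. Consider two terms of large finite level in a finite closed set $G$. We will construct a sequence of pairs whose levels strictly decrease, but never by too much in one step. All terms in the sequence consist of short stacks on top of $G$. No pair can occur twice, so counting the pairs bounds the initial level.

Reading a suitable letter decreases the level, but it may make the stacks too tall. To repair this, we view the tops of the two terms as an equation whose unknowns stand for elements of $G$. Solving it moves the difference into a new pair, consisting of an element of $G$ and a term with a few very tall stacks. We then show that all relevant subterms of the latter are well approximated by short stacks. This leads back to a pair of the required form.

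The loss in one such step depends on the levels met while solving the equation, and these are themselves unknown. However, there are few of them, and the same counting argument bounds each one by a polynomial in the smaller ones.

Section 3.1 deals with tall stacks, Section 3.2 solves the equations, and Section 3.3 combines the two. We use the following constants:
$$v=2n^2,\qquad \Lambda=(32M^4)^n,\qquad K=2M\Lambda,$$
$$H=1+(v+2)K,\qquad N=\bigl(n(|\Gamma|+1)^{H+1}\bigr)^{2n+2}.$$
Thus, $H=2^{O(n^3|\Gamma|)}$ and $N$ is doubly exponential. Note that $N\ge 2(H+1)$ and $N\ge10n^3$.

### 3.1 From Tall Stacks to Short Stacks

A *loop system* consists of $2n$ equations
$$Z_q=r_q\gamma_qY,\qquad Y_q=r'_q\gamma'_qZ\qquad(q\in Q),$$
where $Y,Z$ are unknown tuples of terms, $r_q,r'_q\in Q$, and $1\le|\gamma_q|,|\gamma'_q|\le K$. As the stack words are nonempty, unfolding the equations yields a unique solution. It has at most $2n^2K$ distinct subterms.

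Let $G_{\mathrm{loop}}$ be the set of all subterms of solutions of loop systems. There are at most $N$ loop systems, so $|G_{\mathrm{loop}}|\le N^2$.

Throughout this subsection, $G$ is a closed set containing $G_{\mathrm{loop}}$. The next lemma is the core of the proof.

**Lemma 5.** *Let $h\ge1$, $f\in\mathsf{Stk}_h(G)$, and $t=pX_1\cdots X_\ell\tau$, where $\tau$ is an arbitrary tuple. Suppose $\mathrm{lev}(f,t)\ge k$. For all $m\le\ell$ and $p'\in\mathrm{Pop}(p,X_1\cdots X_m)$, there is $f'\in\mathsf{Stk}_{h+K}(G)$ such that*
$$\mathrm{lev}(f',\,p'X_{m+1}\cdots X_\ell\tau)\ge k-Km.$$

*Proof.* Choose states $p=p_0,p_1,\dots,p_m=p'$ and words $w_i$ of length at most $M$ such that $w_i$ leads from $p_{i-1}X_i$ to $p_i$. Let $t_i=p_iX_{i+1}\cdots X_\ell\tau$, so that $t_i=t_{i-1}\cdot w_i$.

We construct presentations $f_i$ of height at most $h+K$ with $\mathrm{lev}(f_i,t_i)\ge k-Ki$. Let $f_0$ be a presentation of $f$ of height at most $h$. If $f_{i-1}\cdot w_i$ has height at most $h+K$, we take it as $f_i$. This loses at most $M\le K$ levels. Otherwise, we *reset*: we find a suitable $f_i$ in $G_{\mathrm{loop}}$ and present it with height one. It remains to show that this is possible.

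Suppose that a reset is needed at index $z$. For $i<z$, let $h_i$ be the height of $f_i$. Let $h_z$ be the height of $f_{z-1}\cdot w_z$, so that $h_z>h+K\ge h_i$.

At the start and after each reset, the height is at most $h$. Every other step changes it by at most $M$. Since $K=2M\Lambda$, the start and all earlier resets lie more than $2\Lambda$ steps before $z$. For $z-\Lambda\le i\le z$, we thus have
$$h_z-M(z-i)\le h_i\le h_z\qquad\text{and}\qquad h_i>M\Lambda.\tag{2}$$

*Step 1: Indices after which the height drops little.* Let $1\le\lambda\le\Lambda$ be an integer. Choose $j\in\{z-\lambda,\dots,z\}$ minimizing $h_j+j/(2M)$, and put $d=z-j$. By minimality,
$$h_i\ge h_j-\lfloor d/(2M)\rfloor\qquad\text{for } j\le i\le z.\tag{3}$$
Comparing $j$ with $z-\lambda$ and using (2), we get
$$h_z-Md-\frac d{2M}\ \le\ h_j-\frac d{2M}\ \le\ h_{z-\lambda}-\frac\lambda{2M}\ \le\ h_z-\frac\lambda{2M}.$$
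Hence, $\lambda/(4M^2)\le d\le\lambda$.

*Step 2: Two such indices with the same exits.* Apply Step 1 with $\lambda=(32M^4)^r$ for $r=0,\dots,n$. We obtain indices $j_r=z-d_r$ with $d_0\ge1$ and $d_{r+1}\ge8M^2d_r$. The $n+1$ sets
$$P_r=\mathrm{Pop}(p_{j_r},X_{j_r+1}\cdots X_z)$$
satisfy $p_z\in P_0\subseteq P_1\subseteq\dots\subseteq P_n\subseteq Q$. So there is $r$ with $P_r=P_{r+1}$. Call this set $P$, and write
$$j=j_{r+1},\qquad d=d_{r+1},\qquad j'=j_r,\qquad d'=d_r.$$
Let $g=\lfloor d/(2M)\rfloor+Md'+1$. As $d\ge8M^2d'$, we have
$$Mg\le d/2+2M^2d'<d.\tag{4}$$
In particular, $g<h_j$ by (2). We may therefore write
$$f_j=\hat p\,\gamma\,\rho\quad\text{with }|\gamma|=g,\qquad\qquad t_j=p_jX_{j+1}\cdots X_z\,\zeta,$$
where $\rho$ is a tuple of terms and $\zeta_q=qX_{z+1}\cdots X_\ell\tau$. Let $R=\mathrm{Pop}(\hat p,\gamma)$ and $\kappa=k-Kj-K$.

*Step 3: Expressing $\zeta$ in terms of $\rho$.* Let $q\in P=P_r$. Some word $w$ of length at most $Md'$ leads from $t_{j'}$ to $\zeta_q$. The word $u=w_{j+1}\cdots w_{j'}w$ has length at most $Md\le K$, and $t_j\cdot u=\zeta_q$.

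By (3), while $f_j$ reads $u$, its height stays at least
$$h_j-\lfloor d/(2M)\rfloor-Md'=h_j-g+1.$$
So $\rho$ is never reached, and $f_j\cdot u=r_q\gamma_q\rho$ for some $r_q\gamma_q$ reachable from $\hat p\gamma$, with $1\le|\gamma_q|\le g+Md\le K$. By Lemma 4(2),
$$\mathrm{lev}(\zeta_q,\,r_q\gamma_q\rho)\ge\kappa\qquad\text{and}\qquad\mathrm{Pop}(r_q,\gamma_q)\subseteq R.\tag{5}$$

*Step 4: Expressing $\rho$ in terms of $\zeta$.* Let $q\in R$. By (4), there is a word $u$ of length less than $d$ with $f_j\cdot u=\rho_q$. Since $\mathcal A$ is real-time, $u$ cannot remove the $d$ symbols $X_{j+1}\cdots X_z$. Hence, $t_j\cdot u=r'_q\gamma'_q\zeta$ with $1\le|\gamma'_q|\le2d\le K$, and
$$\mathrm{lev}(\rho_q,\,r'_q\gamma'_q\zeta)\ge\kappa\qquad\text{and}\qquad\mathrm{Pop}(r'_q,\gamma'_q)\subseteq P_{r+1}=P.\tag{6}$$

*Step 5: Closing the loop.* Complete the equations $Z_q=r_q\gamma_qY$ for $q\in P$ and $Y_q=r'_q\gamma'_qZ$ for $q\in R$ to a loop system in an arbitrary way. Let $Y,Z$ be its solution. Let $\mu$ be the minimum of all $\mathrm{lev}(\zeta_q,Z_q)$ with $q\in P$ and all $\mathrm{lev}(\rho_q,Y_q)$ with $q\in R$.

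By (5), (6), and Lemma 4(1,3), we have $\mu\ge\min\{\kappa,\mu+1\}$. Thus, $\mu\ge\kappa$. Since $t_z=\zeta_{p_z}$ and $p_z\in P$, the term $f_z=Z_{p_z}\in G_{\mathrm{loop}}$ satisfies $\mathrm{lev}(f_z,t_z)\ge\kappa\ge k-Kz$. ∎

We can now trace a difference that involves tall stacks back to a difference between short ones. We call the elements of $\mathsf{Stk}^2_H(G)\times\mathsf{Stk}^2_H(G)$ *short pairs over $G$*.

**Lemma 6.** *Let $h\ge1$ and $h+dK\le H$. Let $f\in\mathsf{Stk}_h(G)$ and $t\in\mathsf{Stk}^d_B(G)$ satisfy $k_1\le\mathrm{lev}(f,t)\le k_2<\infty$. Then some short pair over $G$ has a level between $k_1-dBK$ and $k_2$.*

*Proof.* We use induction on $d$. If $d=0$, then $(f,t)$ is itself short.

Otherwise, write $t=pX_1\cdots X_\ell\tau$ with $\ell\le B$ and all $\tau_q\in\mathsf{Stk}^{d-1}_B(G)$. Call $(q,i)$ *live* if $q\in\mathrm{Pop}(p,X_1\cdots X_i)$, and let $t_{q,i}=qX_{i+1}\cdots X_\ell\tau$. For every live $(q,i)$, Lemma 5 provides $f_{q,i}\in\mathsf{Stk}_{h+K}(G)$ with
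$$\mathrm{lev}(f_{q,i},t_{q,i})\ge k_1-BK.$$
We take $f_{p,0}=f$.

Among the live $(q,i)$ with $\mathrm{lev}(f_{q,i},t_{q,i})\le k_2$, choose one with maximal $i$. This is possible since $(p,0)$ qualifies. If $i=\ell$, we apply the induction hypothesis to $f_{q,\ell}$ and $\tau_q$.

Suppose $i<\ell$. Let $s=qX_{i+1}\tau'$, where $\tau'_r=f_{r,i+1}$ for $r\in\mathrm{Pop}(q,X_{i+1})$, and $\tau'_r=f$ for all other $r$. The maximality of $i$ and Lemma 4(3) give $\mathrm{lev}(s,t_{q,i})>k_2$. By Lemma 4(1), the short pair $(f_{q,i},s)$ has the same level as $(f_{q,i},t_{q,i})$. ∎

### 3.2 Eliminating Variables

Fix a set $V$ of $v=2n^2$ variables, arranged into $2n$ tuples $\xi^q$ and $\bar\xi^q$ for $q\in Q$. A *head pair* is a pair of finite terms
$$E=p\,\gamma\,(p_q\gamma_q\xi^q)_{q\in Q},\qquad \bar E=\bar p\,\bar\gamma\,(\bar p_q\bar\gamma_q\bar\xi^q)_{q\in Q},$$
in which all stack words have length at most $H+1$. There are at most $N$ head pairs.

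Every pair of terms from $\mathsf{Stk}^2_{H+1}(G)$ has the form $(E\sigma,\bar E\sigma)$ for a head pair and some $\sigma:V\to G$. In particular, there are at most $N|G|^v$ short pairs over $G$.

**Definition 7 (elimination sequence).** For each head pair, we fix a sequence of substitutions $\theta_0,\theta_1,\dots$ as follows. Let $\theta_0$ be the identity. Given $\theta_j$, put
$$e_j=\mathrm{lev}(E\theta_j,\bar E\theta_j).$$
If $e_j=\infty$, stop. Otherwise, fix a shortest witness $u_j$ and consider the terms $(E\theta_j)\cdot u_j$ and $(\bar E\theta_j)\cdot u_j$.

- If neither is a variable, stop with a *clash*.
- Otherwise, one is a variable $y_j$ and the other is a term $W_j\ne y_j$. Let $\eta_j$ be the unique substitution that fixes all variables other than $y_j$ and satisfies $y_j\eta_j=W_j\eta_j$. Put $\theta_{j+1}=\theta_j\eta_j$.

The term $y_j\eta_j$ is obtained by repeatedly substituting $W_j$ for $y_j$, and it does not contain $y_j$. Thus, each step removes one variable for good, and there are at most $v$ steps. The remaining variables are fixed by $\theta_j$. By Lemma 4(5), we have $e_0\le e_1\le\cdots$.

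Let $\mathcal E$ be the set of all finite numbers $e_j$, taken over all head pairs. Then
$$|\mathcal E|\le(v+1)N.\tag{7}$$

The next lemma describes the terms of the sequence by finite terms.

**Lemma 8.** *Let $D\ge N$, and suppose that $\theta_j$ is defined and $e_0,\dots,e_{j-1}\le D$.*

1. *The terms $E\theta_j$ and $\bar E\theta_j$ lie in a closed set of size at most $D^2$.*
2. *If $W_j$ is defined and $e_j\le D$, then $W_j=U_j\theta_j$ for some $U_j\in\mathsf{Stk}^{v+2}_{D+1}(V)$.*

*Proof.* We construct finite closed sets $S_i\subseteq\mathsf{Stk}^{i+2}_{D+1}(V)$ containing $E$, $\bar E$, and $V$, such that $S_i\theta_i$ is closed too. Let $S_0$ consist of $V$ and the subterms of $E$ and $\bar E$.

Suppose that $S_i$ is given, $W_i$ is defined, and $e_i\le D$. By (1), we have $W_i\in\mathsf{Stk}_{D+1}(S_i\theta_i)$. Hence, $W_i=U_i\theta_i$ for some $U_i\in\mathsf{Stk}_{D+1}(S_i)$. We obtain $S_{i+1}$ by adding the subterms of $U_i$. At most $n(D+1)$ of them are new.

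The set $S_{i+1}\theta_i$ is closed and contains $W_i$. It remains closed under application of $\eta_i$. Indeed, only the image of $y_i$ needs checking, and this is $W_i\eta_i$ with $W_i\neq y_i$.

Since $W_j$ is defined only for $j<v$, the second claim follows. For the first, note that
$$|S_j|\le v+2(n+1)n(H+1)+vn(D+1)\le10n^3D\le D^2.\qquad∎$$

An elimination sequence depends only on the head pair. Yet it applies to all instances of that pair. This is where we rely on determinism.

**Lemma 9.** *Let $N\le D<k<\infty$, and suppose that every element of $\mathcal E$ that is at most $k$ is at most $D$. Let $(E,\bar E)$ be a head pair and $\sigma$ a substitution with $\mathrm{lev}(E\sigma,\bar E\sigma)=k$. Then there are $y\in V$ and $U\in\mathsf{Stk}^{v+2}_{D+1}(V)$ such that*
$$k-D\le\mathrm{lev}(y\sigma,U\sigma)\le k.$$

*Proof.* Choose $j$ maximal such that $\theta_j$ is defined, $e_0,\dots,e_{j-1}\le D$, and
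$$\mathrm{lev}(x\sigma,x\theta_j\sigma)>k\qquad\text{for all }x\in V.\tag{8}$$
These conditions hold for $j=0$.

By (8) and Lemma 4(1,4), we have $\mathrm{lev}(E\theta_j\sigma,\bar E\theta_j\sigma)=k$. Lemma 4(5) gives $e_j\le k$, and therefore $e_j\le D$. A clash would survive the substitution $\sigma$ and imply $k\le e_j\le D$. So $y_j$ and $W_j$ are defined, and Lemma 4(2,5) gives
$$\mathrm{lev}(y_j\sigma,W_j\sigma)\ge k-D.$$

We claim that this level is at most $k$. Suppose otherwise, and let $\mu=\mathrm{lev}(y_j\sigma,y_j\eta_j\sigma)$.

- If $W_j$ is a variable, then $y_j\eta_j=W_j$, so $\mu>k$.
- If not, Lemma 4(4) gives $\mathrm{lev}(W_j\sigma,W_j\eta_j\sigma)\ge\mu+1$. Since $W_j\eta_j=y_j\eta_j$, we get $\mu\ge\min\{k+1,\mu+1\}$. Again, $\mu>k$.

By Lemma 4(1,4), condition (8) then holds for $j+1$. This contradicts the choice of $j$ and proves the claim.

Finally, take $U_j$ from Lemma 8. By (8), we have $\mathrm{lev}(U_j\sigma,W_j\sigma)>k$. Hence, $\mathrm{lev}(y_j\sigma,U_j\sigma)=\mathrm{lev}(y_j\sigma,W_j\sigma)$. ∎

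### 3.3 The Equivalence Problem

We now carry out the counting argument.

**Proposition 10.** *Let $G\supseteq G_{\mathrm{loop}}$ be finite and closed, and let $s,t\in G$ have a finite level $e$. Let $D\ge N$ be an upper bound on all elements of $\mathcal E$ that are strictly smaller than $e$. Then*
$$e\le|G|^vD^3.$$

*Proof.* Consider a short pair over $G$ whose level $k$ satisfies $D+1<k\le e$. We transform it in three steps.

First, we read a letter that decreases the level to $k-1$. By (1), applied to the closed set $\mathsf{Stk}_H(G)$, the resulting terms lie in $\mathsf{Stk}^2_{H+1}(G)$. So they have the form $E\sigma$ and $\bar E\sigma$ for a head pair and some $\sigma:V\to G$.

Second, since $D<k-1<e$, we can apply Lemma 9. It yields terms
$$y\sigma\in G\subseteq\mathsf{Stk}_1(G)\qquad\text{and}\qquad U\sigma\in\mathsf{Stk}^{v+2}_{D+1}(G)$$
whose level lies between $k-1-D$ and $k-1$.

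Third, we apply Lemma 6 with $h=1$, $d=v+2$, and $B=D+1$. We obtain a short pair over $G$ whose level is at most $k-1$ and at least
$$k-1-D-(v+2)(D+1)K=k-(D+1)H.$$

Start with the short pair $(s,t)$ and repeat this transformation until the level is at most $D+1$. The pairs obtained are distinct, since their levels are. There are at most $N|G|^v$ of them. Therefore, $e\le N|G|^v(D+1)H\le|G|^vD^3$. ∎

The proposition only requires a bound on the elements of $\mathcal E$ *below* $e$. Thus, we can apply it to the elements of $\mathcal E$ themselves, in increasing order.

**Theorem 11.** *Let $\mathcal A$ be a real-time DPDA with $n$ states and stack alphabet $\Gamma$. Any two inequivalent configurations of height at most $\ell$ are distinguished by a word of length at most*
$$\ell^{\,2n^2}\cdot 2^{2^{2^{2^{O(n^3|\Gamma|)}}}}.$$
*In particular, equivalence of real-time DPDAs is in co-4NEXPTIME.*

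*Proof.* Let $D_0=N$ and $D_{i+1}=D_i^{3v+3}$. We show by induction that the $i$ smallest elements of $\mathcal E$ are at most $D_i$.

Let $e$ be the $(i+1)$-st smallest element. Choose a head pair whose sequence contains $e$, and the least $j$ with $e_j=e$. The numbers $e_0,\dots,e_{j-1}$ are smaller than $e$, so they are at most $D_i$.

By Lemma 8(1), the terms $E\theta_j$ and $\bar E\theta_j$ lie in a closed set of size at most $D_i^2$. Adding $G_{\mathrm{loop}}$ gives a closed set of size at most $D_i^3$. Proposition 10 now yields $e\le D_i^{3v+3}=D_{i+1}$.

By (7), all elements of $\mathcal E$ are thus bounded by
$$D_*=N^{(3v+3)^{(v+1)N}}.$$
The two given configurations have at most $2n\ell+n$ subterms. Together with $G_{\mathrm{loop}}$, these form a closed set of size at most $\ell D_*^3$. By Proposition 10, the level of the configurations is at most $\ell^vD_*^{3v+3}$. As $N=2^{2^{O(n^3|\Gamma|)}}$, this is the stated bound.

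Two automata are compared by viewing their initial configurations as configurations of their disjoint union. To establish inequivalence, we guess a word within the bound and run both automata on it. ∎

## 4 Relation with Arbitrary Deterministic Pushdown Automata

In this section, we compare a real-time DPDA $\mathcal A$ with an arbitrary DPDA $\mathcal B$. The idea is to remove the stack of $\mathcal B$ from the problem. If two words pop the same symbol of $\mathcal B$ into the same state, then they must lead $\mathcal A$ to equivalent configurations. Conditions of this kind compare $\mathcal A$ only with itself.

We use the normal form from the complementation of DPDAs [8, Chapter 10], which can be computed in polynomial time. On every input, $\mathcal B$ reads the whole word and then halts after finitely many $\varepsilon$-moves. It accepts iff it halts in a final state.

Below, $p,q,r$ are states of $\mathcal B$, the symbols $X,Y$ are from its stack alphabet, and $\mathrm{Pop}$ refers to $\mathcal B$. For $r\in\mathrm{Pop}(p,X)$, let $w_{pXr}$ be the input of a fixed shortest run from $pX$ to $r$. As in Lemma 4(6), its length is at most exponential.

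Let $\mathcal R$ be the least set of pairs $(pX,c)$, with $c$ a configuration of $\mathcal A$, that contains the pair of initial configurations and has the following property. If $(pX,c)\in\mathcal R$ and $pX\xrightarrow{a}qY_1\cdots Y_i$ is a move of $\mathcal B$, where $a\in\Sigma\cup\{\varepsilon\}$, then

- $(qY_1,\ c\cdot a)\in\mathcal R$ if $i\ge1$, and
- $(rY_2,\ c\cdot aw_{qY_1r})\in\mathcal R$ if $i=2$ and $r\in\mathrm{Pop}(q,Y_1)$.

The following characterization is proved in Appendix B.

**Lemma 12.** *We have $L(\mathcal A)=L(\mathcal B)$ iff every $(pX,c)\in\mathcal R$ satisfies the following conditions.*

1. *If $pX$ has no $\varepsilon$-move, then $p$ is final iff the state of $c$ is.*
2. *For every move $pX\xrightarrow{a}r_0Y_1\cdots Y_i$ and all states $r_1,\dots,r_i$ with $r_l\in\mathrm{Pop}(r_{l-1},Y_l)$ for $1\le l\le i$,*
$$c\cdot a\,w_{r_0Y_1r_1}\cdots w_{r_{i-1}Y_ir_i}\ \equiv\ c\cdot w_{pXr_i}.$$

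The set $\mathcal R$ is infinite in general, but it suffices to test finitely many of its elements. As before, $n$ is the number of states of $\mathcal A$.

**Lemma 13.** *Let $T\subseteq\Gamma^*\bot$ be accepted by a nondeterministic finite automaton with $m$ states. Let $s$ be a state of $\mathcal A$, and let $u,u'\in\Sigma^{\le\ell}$. If $s\alpha\cdot u\equiv s\alpha\cdot u'$ holds for all $\alpha\in T$ of length at most $\ell+m(n+1)$, then it holds for all $\alpha\in T$.*

*Proof.* By the Malcev–Neumann theorem [12], the ring $\mathbb Q\langle\!\langle\Sigma\rangle\!\rangle$ of noncommutative power series embeds into a division ring $\mathbb D$. Write $[c]$ for the sum of all words in the language of $c$. For $\beta\in\Gamma^*\bot$, let $\mathbf x_\beta\in\mathbb D^{n+1}$ be the column consisting of the series $[s'\beta]$, for all states $s'$ of $\mathcal A$, followed by the entry $1$.

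For states $s',s''$ of $\mathcal A$ and $Z\in\Gamma$, let $A_{s'Zs''}$ be the sum of the words leading from $s'Z$ to $s''$. Let $b_{s'Z}$ be the sum of the words leading from $s'Z$ to a final state with nonempty stack. By determinism,
$$[s'Z\beta]=b_{s'Z}+\sum_{s''}A_{s'Zs''}\,[s''\beta].$$
Thus, $\mathbf x_{Z\beta}=C_Z\,\mathbf x_\beta$ for a matrix $C_Z$ that depends only on $Z$.

For a state $z$ of the finite automaton, let $\mathcal V_i(z)$ be the right $\mathbb D$-span of all $\mathbf x_\beta$ such that $\beta\in\Gamma^*\bot$ is accepted from $z$ and $|\beta|\le i$. For $i\ge1$,
$$\mathcal V_{i+1}(z)=\mathcal V_1(z)+\sum_{z\xrightarrow{Z}z'}C_Z\,\mathcal V_i(z').$$
These spaces grow with $i$, and they are stationary once a step changes none of them. The sum of their dimensions is at most $m(n+1)$. So they are stationary from $i=m(n+1)$ on.

Now let $\alpha\in T$ be longer than $\ell$. Write $\alpha=\gamma\beta$ with $|\gamma|=\ell$, and let $z$ be the state reached after $\gamma$ in an accepting run. While reading $u$ or $u'$, the automaton $\mathcal A$ does not inspect the stack below $\gamma$. Hence, there is a row vector $\mathbf r$ such that
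$$[s\gamma\beta'\cdot u]-[s\gamma\beta'\cdot u']=\mathbf r\,\mathbf x_{\beta'}\qquad\text{for all }\beta'\in\Gamma^*\bot.$$
By assumption, $\mathbf r$ vanishes on $\mathcal V_{m(n+1)}(z)$. This space contains $\mathbf x_\beta$. ∎

**Theorem 14.** *Given a real-time DPDA $\mathcal A$ and an arbitrary DPDA $\mathcal B$, one can decide in co-4NEXPTIME whether $L(\mathcal A)=L(\mathcal B)$.*

*Proof.* The set $\mathcal R$ is generated by a pushdown system of exponential size. Its stack is that of $\mathcal A$. Its control state stores a pair $pX$, a state of $\mathcal A$, and the suffix of $a$ or of $aw_{qY_1r}$ that $\mathcal A$ has yet to read. The elements of $\mathcal R$ are the reachable configurations in which this suffix is empty.

The reachable configurations of a pushdown system are accepted by a finite automaton that can be computed in polynomial time [5]. For all $pX$ and $s$, we thus obtain a finite automaton of exponential size for
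$$\{\alpha\mid(pX,s\alpha)\in\mathcal R\}.$$

The first condition of Lemma 12 amounts to emptiness tests for these automata. By Lemma 13, if the second condition fails, then it fails for two configurations of $\mathcal A$ of exponential height. By Theorem 11, these have a witness of fourfold exponential length. We can guess the two configurations and the witness. ∎

## 5 Conclusion

For deterministic pushdown automata, observing that a move takes place is enough to make equivalence elementary, and only one of the two automata has to be observable in this sense.

The main remaining question is whether unrestricted $\varepsilon$-moves can be allowed on both sides. The decisive use of the real-time assumption is Step 4 of Lemma 5, where a short word cannot remove a tall stack. With $\varepsilon$-moves, a single letter may remove arbitrarily many symbols, and that argument fails.

We did not try to minimize the number of exponentials. One of them comes from the length of popping words, one from counting head pairs, and two from iterating a polynomial bound over $\mathcal E$. Nothing known rules out a polynomial-time algorithm.

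## A Proof of Lemma 4

Items 1 and 2 are immediate from the definition of levels.

For item 3, the two terms have the same outputs as long as the stack $\gamma$ has not been emptied. Emptying it takes at least $|\gamma|$ letters and leads to a pair $(\tau_q,\tau'_q)$ with $q\in\mathrm{Pop}(p,\gamma)$.

Item 4 is similar. The outputs agree until $t$ reaches a variable $x$, at which point the pair is $(x\sigma,x\sigma')$. This takes at least one letter unless $t$ is a variable.

For item 5, reading a letter commutes with substitution on every term that is not a variable. Let $|u|<\mathrm{lev}(s,t)$. If no prefix of $u$ leads $s$ or $t$ to a variable, then $\sigma$ does not affect the outputs. Otherwise, the shortest such prefix leads both to the same variable, and $(s\sigma)\cdot u=(t\sigma)\cdot u$. This proves the inequality.

Now let $u$ be a shortest witness. A proper prefix of $u$ that leads one term to a variable would lead both to that variable, so $u$ would not be a witness. Hence, reading $u$ commutes with $\sigma$.

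For item 6, it suffices to treat a single symbol. A run from $pX$ to $q$ consists of one move followed by at most two runs of the same kind. This gives a binary tree labeled with triples from $Q\times\Gamma\times Q$, with one node per move. In a shortest run, no triple repeats along a branch. So the tree has fewer than $2^{n^2|\Gamma|}$ nodes. ∎

## B Proof of Lemma 12

Suppose $L(\mathcal A)=L(\mathcal B)$. By induction on the definition of $\mathcal R$, for every $(pX,c)\in\mathcal R$ there is a word $u$ that leads $\mathcal A$ to $c$ and $\mathcal B$ to some configuration $pX\beta$. This gives condition 1. After $u$, both words in condition 2 lead $\mathcal B$ to $r_i\beta$. So the two resulting inputs have the same residual in $L(\mathcal B)=L(\mathcal A)$, which gives condition 2.

Conversely, assume both conditions. We prove two statements for all $(pX,c)\in\mathcal R$, each by induction on the number of moves of $\mathcal B$. We use that $\equiv$ is preserved by reading words.

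**(a)** *If $\mathcal B$ has a run on $u$ from $pX$ to $r$, then $c\cdot u\equiv c\cdot w_{pXr}$.*

The run consists of a move $pX\xrightarrow{a}r_0Y_1\cdots Y_i$ followed by runs on words $u_l$ from $r_{l-1}Y_l$ to $r_l$, where $r_i=r$. By the definition of $\mathcal R$ and the induction hypothesis, we may replace the words $u_l$ by $w_{r_{l-1}Y_lr_l}$, from left to right. Condition 2 then gives the claim.

**(b)** *If $\mathcal B$ has a run on $u$ from $pX$ to $p'X'\beta$, then $c\cdot u\equiv c'$ for some $(p'X',c')\in\mathcal R$.*

This is clear for the empty run. Otherwise, let $pX\xrightarrow{a}qY_1\cdots Y_i$ be the first move, where $i\geq 1$.

- If $Y_1$ is never popped, we apply the induction hypothesis to $(qY_1,c\cdot a)$.
- Otherwise, $i=2$, and some factor $u_1$ pops $Y_1$ and leads to a state $r$. By (a), we have $c\cdot au_1\equiv c\cdot aw_{qY_1r}$. We apply the induction hypothesis to $(rY_2,c\cdot aw_{qY_1r})$.

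Finally, apply (b) to the initial pair and the complete run of $\mathcal B$ on a word $u$. This run ends in a configuration without an $\varepsilon$-move. By condition 1, $\mathcal A$ accepts $u$ iff $\mathcal B$ does. ∎
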